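\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sch}{\operatorname{Sch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\begin{center}
{\Large\bf
Existence of time-periodic solutions near every Bernoulli mode \\[0.5ex]
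for the motion of an inextensible hanging string}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the full nonlinear equations for an inextensible string hanging under gravity, with one fixed end and one free end.
We prove that each linear oscillation found by Daniel Bernoulli gives rise to $C^\infty$ time-periodic planar motions,
for a set of frequencies of asymptotically full measure below the linear frequency.
These are global classical solutions which are not rigid motions.
No assumption on the zeros of the Bessel function is needed.
We first reduce the linearized system, which is degenerate and nonlocal, to one scalar equation at the fixed end.
We then invert this equation and apply a Nash--Moser iteration.
\end{abstract}

\section{Introduction}
This paper deals with global solutions of the boundary value problem
\begin{equation}\label{HS}
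\begin{cases}
 \ddot{\bm{x}}-(\tau\bm{x}')'=\bm{g}, \quad |\bm{x}'|=1 &\mbox{in}\quad (0,1)\times\mathbb{R}, \\
 \bm{x}=\bm{0} &\mbox{on}\quad \{s=1\}\times\mathbb{R}, \\
 \tau=0 &\mbox{on}\quad \{s=0\}\times\mathbb{R}
\end{cases}
\end{equation}
for the position $\bm{x}(s,t)$ and the tension $\tau(s,t)$ of a hanging string.
The arc length $s$ is measured from the free end, dots and primes stand for $\partial_t$ and $\partial_s$, and $\bm{g}=(0,0,-1)$.
Linearization at the rest state $\bm{x}=(0,0,s-1)$, $\tau=s$ gives $\ddot{y}=(sy')'$ for a horizontal displacement $y$.
Its normal modes
\begin{equation}\label{mode}
y=J_0(j_n\sqrt{s})\cos\omega_nt, \qquad \omega_n=\tfrac12j_n \qquad (n=1,2,\ldots),
\end{equation}
where $j_n$ is the $n$-th positive zero of the Bessel function $J_0$, go back to Daniel Bernoulli; see Watson \cite[Chapter 1]{Watson}.
Our aim is to show that all of these oscillations persist in the nonlinear problem \eqref{HS}.

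\medskip
The existence theory for classical solutions of \eqref{HS} is local in time.
Reeken \cite{Reeken} treated an infinite string, and Preston \cite{Preston} a finite string without gravity.
With gravity, Iguchi and Takayama obtained a priori estimates \cite{IT1}, solved the linearized system \cite{IT2}, and proved local well-posedness \cite{IT3};
see \cite{IT4} for closed strings.
\c{S}eng\"ul and Vorotnikov \cite{SV} constructed global solutions in the sense of Young measures.
The computations of Thess, Zikanov, and Nepomnyashchy \cite{TZN} indicate that strings can develop singularities.
To our knowledge, the only non-stationary solutions of \eqref{HS} known to be smooth for all time are the rigid rotations of Kolodner \cite{Kolodner},
which are governed by an ordinary differential equation.
Periodic solutions have been obtained for semilinear models with a prescribed tension, for example by Yamaguchi \cite{Yamaguchi}.

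\medskip
The first difficulty is that small divisors occur in a quasilinear wave equation.
For semilinear equations we refer to Craig and Wayne \cite{CW} and Berti and Bolle \cite{BB}.
We follow the strategy introduced for standing water waves by Plotnikov and Toland \cite{PT} and Iooss, Plotnikov, and Toland \cite{IPT}:
the linearized operator is brought to constant coefficients up to a smoothing remainder.
Here this requires the linearization of a circle diffeomorphism, namely the return map of a signal which runs from the fixed end to the free end and back.
Such maps appear in Cooper's work \cite{Cooper} on moving boundaries, and we linearize ours by the method of Herman \cite{Herman}.
Related null coordinates were constructed by Chatzikaleas and Smulevici \cite{CS}.
We also mention the periodic sound waves of Temple and Young \cite{TY} and the quasi-periodic solutions of quasilinear Klein--Gordon equations in \cite{KG}.
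These works concern local, non-degenerate equations.

The second difficulty is that \eqref{HS} degenerates at $s=0$ and that the tension is nonlocal.
As observed in \cite{IT2}, the variation of the tension is not a lower order term, and its principal part solves a two-point boundary value problem.
We treat $s$ as the evolution variable and integrate from the free end.
The homogeneous linearized system then has one family of solutions made of Bessel waves,
and another built on the two-point boundary value problem of \cite{IT2}.
Combining them, we are left with a scalar equation at the fixed end.

The third difficulty is that \eqref{HS} has no parameter with which to avoid resonances $j_k=lj_n$, and we do not know whether these occur.
We show that every resonance relevant to our problem has $l>30$, and that the nonlinearity removes it.

\medskip
The paper is arranged in the following way.
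Section \ref{sect:main} contains the main result, Theorem \ref{Th}, and a reformulation of the problem.
In Section \ref{sect:Bessel} we prove the required facts on Bessel functions.
In Section \ref{sect:app} we construct approximate solutions, and in Section \ref{sect:char} characteristic coordinates.
The linearized system is reduced to the fixed end in Section \ref{sect:lin1} and inverted in Section \ref{sect:lin2}.
Theorem \ref{Th} is proved in Section \ref{sect:exist}.

\medskip
\noindent
{\bf Notation}. \
We put $\mathbb{T}=\mathbb{R}/2\pi\mathbb{Z}$.
On $\mathbb{T}$, $D$ is the Fourier multiplier with symbol $l$, and $\partial^{-1}$ is the multiplier with symbol $(\ii l)^{-1}$ for $l\ne0$ and $0$ for $l=0$.
The Schwarzian derivative is $\Sch f=(f''/f')'-\frac12(f''/f')^2$.
Lebesgue measure is written $|\cdot|$.
Constants, including those implicit in $\lesssim$ and $O(\cdot)$, may depend on $n$ and on the order of the norm, but not on the small parameters.

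\section{Main result}\label{sect:main}
We put $E(r)=J_0(r)^2+J_1(r)^2$ and
\[
\gamma_n=\frac{j_n^3}{64J_1(j_n)^2}\int_0^{j_n}\Bigl(r\bigl(E(r)-E(j_n)\bigr)^2-\frac{3J_1(r)^4}{r}\Bigr)\dd r.
\]

\begin{theorem}\label{Th}
Let $n$ be any positive integer.
Then $\gamma_n>0$, and there exists a measurable set $\Omega_n\subset(0,\omega_n)$ with
\[
\lim_{\eta\to+0}\frac{|\Omega_n\cap(\omega_n-\eta,\omega_n)|}{\eta}=1
\]
such that for every $\omega\in\Omega_n$ the problem \eqref{HS} has a solution $(\bm{x},\tau)\in C^\infty([0,1]\times\mathbb{R})$ with the following properties.
\begin{enumerate}
\item[{\rm (i)}] It lies in the plane $x_2=0$, is even in $t$, and has least period $2\pi/\omega$.
\item[{\rm (ii)}] The tension satisfies $\tau(s,t)\geq\frac12s$.
\item[{\rm (iii)}] With $A=\sqrt{(\omega_n-\omega)/\gamma_n}$, we have in $C^2([0,1]\times\mathbb{R})$
\[
\bm{x}=\bigl(AJ_0(j_n\sqrt{s})\cos\omega t,\,0,\,s-1\bigr)+O(A^2), \qquad \tau=s+O(A^2).
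\]
\end{enumerate}
\end{theorem}

\begin{remark}
Property {\rm (ii)} is the stability condition under which the initial boundary value problem is well-posed \cite{IT3}.
Thus there are non-vertical shapes, arbitrarily close to the vertical one, from which a string released at rest moves smoothly forever.
The planar oscillations bifurcate towards $\omega<\omega_n$, whereas the rotations in \cite{Kolodner} bifurcate towards $\omega>\omega_n$.
We make no claim about frequencies outside $\Omega_n$ or about the dynamical stability of the solutions.
\end{remark}

From now on $n$ is fixed, $j=j_n$, and $S=j^2/4$.
We work in the plane $x_2=0$ and renumber its coordinates as $(x_1,x_2)$.
It is convenient to look for a $2\pi$-periodic motion of a string of length $S$ under a gravity of strength $\lambda$ close to $1$.
For $U=(\theta,p)$ we put
\[
\bm{e}=(\sin\theta,\cos\theta), \quad \bm{n}=(\cos\theta,-\sin\theta), \quad \bm{x}=-\int_s^S\bm{e}\dd s, \quad \tau=sp,
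\]
and
\[
\Phi(U,\lambda)=\ddot{\bm{x}}-(\tau\bm{e})'+(0,\lambda).
\]
If $\Phi(U,\lambda)=0$, then a solution of \eqref{HS} is given by
\begin{equation}\label{scale}
S^{-1}\bm{x}(Ss,\omega t), \qquad (\lambda S)^{-1}\tau(Ss,\omega t), \qquad \omega=\sqrt{S/\lambda}.
\end{equation}

Through $s=r^2/4$ we identify a function of $(s,t)$ with a function on $\Sigma=[-j,j]\times\mathbb{T}$ which is even in $r$.
Since $\partial_s=2r^{-1}\partial_r$ preserves smooth even functions, these are smooth in $(s,t)$ up to $s=0$.
We write $\|\cdot\|_k$ for the norm of $H^k(\Sigma)$ or $H^k(\mathbb{T})$, where $k$ is real.
Among the smooth real functions on $\Sigma$ which are even in $r$ and in $t$,
let $\sP$ consist of those with $f(t+\pi)=f(t)$, and $\sA$ of those with $f(t+\pi)=-f(t)$.
We use the same letters for functions on $\mathbb{T}$.
Then $\Phi(\cdot,\lambda)$ maps $\sA\times\sP$ into itself.

\section{Basic properties of the Bessel functions}\label{sect:Bessel}
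We use the standard recurrence, product, and asymptotic formulas in \cite{Watson}, together with the following known facts:
\begin{equation}\label{known}
|J_k|\leq\frac{1}{\sqrt2}\ \ (k\geq1), \quad j_1=2.404\ldots, \quad J_1(j_1)^2=0.2695\ldots, \quad \int_0^\infty\frac{J_1(r)^4}{r}\dd r=\frac{1}{\pi^2}.
\end{equation}
For the integral, see \cite[6.579]{GR}.
The set of resonant harmonics is
\[
\sR=\{l\geq1 \,;\, l\mbox{ is odd and }J_0(lj)=0\}.
\]

\begin{lemma}\label{lem:zeros}
Every $l\in\sR\setminus\{1\}$ satisfies $l>4\pi j>30$, and no two elements of $\sR$ differ by $2$.
Moreover, $\sin lj\ne0$ for $l=2,4,6$.
\end{lemma}

\begin{proof}
Write $j_k=(k-\frac14)\pi+\vartheta_k$, so that $\vartheta_k\to0$.
The function $\sqrt{x}J_0(x)$ solves $v''+(1+\frac{1}{4x^2})v=0$.
By Sturm's theorem $j_{k+1}-j_k<\pi$, so $\vartheta_k$ decreases.
For $\psi(x)=x-\frac{1}{8x}$, the functions $(\psi')^{-1/2}\sin(\psi-\mathrm{const})$ solve $v''+(\psi'^2+\frac12\Sch\psi)v=0$.
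Here $\psi'^2>1+\frac{1}{4x^2}$ and $\Sch\psi>0$.
Hence $\psi(j_{k+1})-\psi(j_k)>\pi$, so $\vartheta_k-\frac{1}{8j_k}$ increases.
We conclude that
\[
0<\vartheta_{k+1}<\vartheta_k<\frac{1}{8j_k}<0.06.
\]
If $lj=j_k$ with an odd $l\geq3$, then $l\vartheta_n-\vartheta_k$ is a positive multiple of $\frac\pi2$, which gives $l>4\pi j$.
The difference of two zeros is within $0.06$ of $\pi\mathbb{Z}$, whereas $2j$ is within $0.12$ of $\frac\pi2+\pi\mathbb{Z}$.
This gives the second assertion.
For $l=2,4,6$ we have $lj\in\frac\pi2\mathbb{Z}+l\vartheta_n$ and $0<l\vartheta_n<\frac\pi2$.
\end{proof}

Let $\|\cdot\|$ be the norm of $L^2((0,S),\mathrm{d}s)$, and put
\[
u_l(s)=J_0(2l\sqrt{s}), \qquad \Theta=u_1'=-\frac{J_1(2\sqrt{s})}{\sqrt{s}}, \qquad Q_l(s)=\int_s^S\Theta u_l'\dd s.
\]
We have $-(su_l')'=l^2u_l$ and $s\Theta''+2\Theta'+\Theta=0$.
From $\frac{\mathrm{d}}{\mathrm{d}r}E=-2J_1^2/r$ we get
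\begin{equation}\label{ints}
Q_1(s)=E(2\sqrt{s})-E(j), \qquad \int_0^\sigma u_l^2\dd s=\sigma E(2l\sqrt\sigma).
\end{equation}

\begin{lemma}\label{lem:twist}
The number
\[
\lambda_2=\frac{1}{8\|u_1\|^2}\Bigl(4\|Q_1\|^2-3\int_0^Ss\Theta^4\dd s\Bigr)
\]
is positive, and $\gamma_n=\frac12\omega_n\lambda_2S^2$.
\end{lemma}

\begin{proof}
The identity follows from \eqref{ints} and the substitution $s=r^2/4$.
The product formula reads $-\Theta=\prod_k(1-s/\sigma_k)$ with $\sigma_k>3$ and $\sum_k\sigma_k^{-1}=\frac12$.
For $s\leq3$ it gives $\Theta^2\leq\mathrm{e}^{-s}$, and so $E(2\sqrt{s})=1-\int_0^s\Theta^2\geq\mathrm{e}^{-s}$.
Since $E(j)\leq E(j_1)<0.27$ and $\log(1/0.27)<1.31<S$, we obtain
\[
4\|Q_1\|^2\geq4\int_0^{\log(1/0.27)}(\mathrm{e}^{-s}-0.27)^2\dd s>0.65.
\]
On the other hand, $3\int_0^Ss\Theta^4\dd s=6\int_0^jr^{-1}J_1^4\dd r\leq6/\pi^2<0.61$.
\end{proof}

The next inequality will remove the resonances.

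\begin{lemma}\label{lem:nondeg}
For $l\in\sR\setminus\{1\}$ we have $3\int_0^Ss\Theta^2u_l'^2\dd s>2(l^2+1)\|Q_l\|^2$.
\end{lemma}

\begin{proof}
We compare both sides with $B=\|\Theta u_l\|$.
The function $H(x)=xE-J_0J_1$ satisfies $H'=J_0J_1/x$ and $|H-xE|\leq\frac12E$, so $|H'/H|\leq1/(x(2x-1))$.
Hence the ratio of two values of $xE(x)$ on $[30,\infty)$ is at least $\frac{59}{60}\cdot\frac{59}{61}>0.95$.
Since $|\Theta|\geq\frac78$ on $[0,\frac14]$, \eqref{ints} gives $B^2\geq\frac{49}{64}\cdot\frac14E(l)\geq0.72\,j^{-1}\|u_l\|^2$.
Thus
\begin{equation}\label{ulB}
\|u_l\|\leq1.2\sqrt{j}\,B.
\end{equation}
Integration by parts gives $Q_l=-\Theta u_l-R$, where $R=\int_s^S\Theta'u_l\dd s$ satisfies
\[
l^2R=s\Theta'u_l'-S\Theta'(S)u_l'(S)+\int_s^Ss\Theta''u_l'\dd s.
\]
By \eqref{known}, both $\sqrt{s}|\Theta'|=\frac12|J_1+J_3|$ and $s^{3/2}|\Theta''|=|J_3|$ are at most $1/\sqrt2$.
We also have $\|\sqrt{s}u_l'\|=S|u_l'(S)|=l\|u_l\|$.
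Hardy's inequality $\|\int_s^Sf\|\leq2\|sf\|$ therefore yields $\|R\|\leq2\sqrt2\,\|u_l\|/l$.
By \eqref{ulB} and $l>4\pi j$, this is at most $0.18B$.
Hence $\|Q_l\|^2\leq1.4B^2$.

Integrating by parts again and using $|\Theta'|\leq\frac12$ and \eqref{ulB}, we find
\[
\int_0^Ss\Theta^2u_l'^2\dd s=l^2B^2+\int_0^S(s\Theta'^2-\Theta\Theta'-\Theta^2)u_l^2\dd s\geq(l^2-1-0.6\sqrt{j})B^2.
\]
Finally, $3(l^2-1-0.6\sqrt{j})>2.8(l^2+1)$ for $l>4\pi j>30$.
\end{proof}

\section{Approximate solutions and tame estimates}\label{sect:app}
\begin{lemma}\label{lem:app}
There exist polynomials
\[
\theta^\ve=\ve\theta_1+\ve^3\theta_3+\cdots, \qquad p^\ve=1+\ve^2p_2+\ve^4p_4+\cdots, \qquad \lambda^\ve=1+\lambda_2\ve^2+\lambda_4\ve^4+\cdots,
\]
where $\theta_i\in\sA$ and $p_i\in\sP$ are trigonometric polynomials in $t$ of degree at most $i$,
such that $\ve^{-31}\Phi(U^\ve,\lambda^\ve)$ is smooth in $(\ve,r,t)$ for $U^\ve=(\theta^\ve,p^\ve)$.
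Here $\lambda_2$ is as in Lemma \ref{lem:twist}, and
\begin{equation}\label{tau2}
\theta_1=\Theta\cos t, \qquad \tau_2:=sp_2=\lambda_2s+\frac12s\Theta^2\cos^2t-\cos2t\int_0^sQ_1\dd s.
\end{equation}
\end{lemma}

\begin{proof}
We make the coefficient of $\ve^i$ in $\Phi$ vanish for $i=1,\ldots,30$.
It is horizontal for odd $i$ and vertical for even $i$.
The choice of $\theta_1$ settles $i=1$.
For even $i$ the equation is $(sp_i)'=\lambda_i+(\mbox{known terms})$, which determines $p_i-\lambda_i$.
For $i=2$ this gives \eqref{tau2}.
For odd $i\geq3$, the function $b_i=-\int_s^S\theta_i\dd s$ has to solve
\[
\ddot{b}_i-(sb_i')'=-\lambda_{i-1}u_1\cos t+(\mbox{known terms}), \qquad b_i|_{s=S}=0.
\]
Each harmonic $\cos lt$, with $l\leq i$ odd, leads to an equation $-(sb')'-l^2b=F$.
The Volterra equation $b'(s)=-\int_0^1(F+l^2b)(\sigma s)\dd\sigma$ provides a smooth solution.
If $3\leq l\leq29$, then $u_l(S)\ne0$ by Lemma \ref{lem:zeros}, and we achieve $b(S)=0$ by adding a multiple of $u_l$.
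If $l=1$, then $b(S)=0$ is equivalent to $\int_0^SFu_1\dd s=0$, which determines $\lambda_{i-1}$.

The coefficient $X$ of $\ve^3$ in $x_1$ solves $\ddot{X}-(sX')'=(\tau_2\Theta\cos t)'$.
So the condition for $i=3$ is
\begin{equation}\label{solv}
\iint\tau_2\Theta^2\cos^2t\dd s\dd t=0.
\end{equation}
Since $\Theta^2=-Q_1'$, this is the formula for $\lambda_2$ in Lemma \ref{lem:twist}.
\end{proof}

In the rest of the paper $\delta>0$ is sufficiently small, and
\[
\ve\in I=[\tfrac12\delta,\delta], \qquad U=U^\ve+V, \qquad V\in\sA\times\sP, \qquad \Lambda_k=\delta^{-8}\|V\|_k.
\]
We call $(\ve,V)$ \emph{admissible} if $\Lambda_{k_1}\leq1$.
The letters $k_0$ and $\mu$ denote integers which are independent of $k$, $\delta$, $\ve$, and $V$, and which will be increased finitely many times.
The integer $k_1$ is fixed at the end of Section \ref{sect:lin2}, larger than the finitely many fixed indices used until then.
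The following definition concerns objects depending on an admissible pair, and its constants are uniform in $\delta$, $\ve$, and $V$.

\begin{definition}
{\rm (i)} A function $A$ on $\Sigma$ or $\mathbb{T}$, or a number, is \emph{regular} if
\[
A=\sum_{i=0}^4\ve^iA_i+\ve^5\tilde{A}, \qquad \|\tilde{A}\|_k\leq C_k(1+\Lambda_{k+\mu}) \quad (k\geq0),
\]
where $A_i$ is smooth, is independent of $\delta$, $\ve$, and $V$, and is a trigonometric polynomial in $t$ of degree at most $i$.
For a regular function, $A=O(\ve^i)$ means $A_0=\cdots=A_{i-1}=0$.

{\rm (ii)} A linear operator $R$ between functions on $\Sigma$ or $\mathbb{T}$ belongs to $\Op(d)$ if
\[
\|Rg\|_k\leq C_k\bigl(\|g\|_{k+d}+\Lambda_{k+\mu}\|g\|_{k_0+d}\bigr) \quad\mbox{for}\quad k\geq k_0.
\]
\end{definition}

\begin{lemma}\label{lem:calc}
{\rm (i)} The components of $U$ are regular.
Regularity is preserved by sums, products, smooth functions, derivatives, traces, and division by $r$ of a function vanishing at $r=0$.
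It is also preserved by integration in $r$, by solving Cauchy problems for ordinary differential equations in $r$,
and by composition with or inversion of diffeomorphisms which differ from $(r,t)\mapsto(r,t+c_0+c_1r)$ by a regular function of size $O(\ve)$.

{\rm (ii)} Multiplication by a regular function and composition with such a diffeomorphism belong to $\Op(0)$.
Moreover, $\Op(d)\Op(d')\subset\Op(d+d')$.

{\rm (iii)} If $R\in\eta\Op(-\frac12)$ and $\eta$ is small in terms of the constant $C_{k_0}$, then $1+R$ is invertible and $(1+R)^{-1}\in\Op(0)$.
\end{lemma}

\begin{proof}
The operations in (i) are smooth tame maps; see Hamilton \cite[Part II]{Hamilton}.
That is, they and their derivatives satisfy estimates which lose a fixed number of derivatives and are linear in the highest norm.
For the division we use $f(r)/r=\int_0^1f_r(\sigma r)\dd\sigma$.
Taylor's formula in $\ve$ then gives the expansion and the bound of the remainder.
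The terms of order zero do not depend on $t$.
So the coefficient of $\ve^i$ is built from products of coefficients whose orders add up to $i$, by linear operations commuting with translations in $t$.
Its degree is therefore at most $i$.

Assertion (ii) consists of Moser's inequalities for products and compositions, combined with $\Lambda_{k_1}\leq1$.
In (iii), the Neumann series for the solution of $g+Rg=f$ converges in $H^{k_0}$.
The equation shows that $g$ is smooth if $f$ is, and that
$\|g\|_k\leq\|f\|_k+C_k(\|g\|_{k-1/2}+\Lambda_{k+\mu}\|g\|_{k_0})$.
We absorb $\|g\|_{k-1/2}$ by interpolation.
\end{proof}

\section{Characteristic coordinates}\label{sect:char}
Put $c=\sqrt{p}$.
The principal part of the linearized system is
\[
Pb=\ddot{b}-(\tau b')'=\ddot{b}-r^{-1}(rc^2b_r)_r.
\]
Let $\Gamma_r(t)$ solve $\partial_r\Gamma_r=1/c(r,\Gamma_r)$ with $\Gamma_0=\id$.
As $r$ runs from $-j$ to $j$, this characteristic goes from the fixed end to the free end and back.
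Its return map is $\varphi=\Gamma_j\circ\Gamma_{-j}^{-1}$.
By a circle map we mean a smooth increasing diffeomorphism of $\mathbb{R}$ commuting with $t\mapsto t+\pi$.
Then $\varphi$ is a circle map, and we denote its rotation number $\lim_{k\to\infty}\varphi^k(0)/k$ by $2L$.
We put
\[
\sD=\{\alpha\in\mathbb{R} \,;\, |\sin l\alpha|\geq\delta^3l^{-3/2}\mbox{ for }l=1,2,\ldots\}.
\]
The next lemma is due to Herman \cite{Herman}.
We recall his argument because we need the dependence on $\delta$.

\begin{lemma}\label{lem:Herman}
Let $f$ be a circle map with rotation number $2\alpha$, where $\alpha\in\sD$, and suppose $\|f'-1\|_6\leq\delta^4$.
Then there is a unique circle map $h$ with $h(0)=0$ and $f\circ h=h(\cdot+2\alpha)$.
It satisfies $\|h-\id\|_k\leq C_k\delta^{-3}\|f'-1\|_{k+6}$ for $k\geq0$, and $\frac12\leq h'\leq2$.
\end{lemma}

\begin{proof}
We work with $\pi$-periodic functions.
Let $\mathcal{H}$ be the multiplier with symbol $(\mathrm{e}^{2\ii l\alpha}-1)^{-1}$ for $l\ne0$ and $0$ for $l=0$.
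Then $\|\mathcal{H}g\|_k\lesssim\delta^{-3}\|g\|_{k+3/2}$.
For $v\in H^1$ with mean zero, let $h_v$ commute with $t\mapsto t+\pi$ and satisfy $h_v(0)=0$ and $h_v''/h_v'=v$.
On the unit ball of $H^1$, the map $v\mapsto G(v)=((\Sch f)\circ h_v)h_v'^2\in H^2$ has norm and Lipschitz constant $O(\|f'-1\|_6)$.
By the contraction principle,
\[
v=\partial^{-1}\bigl(\tfrac12v^2+\mathcal{H}G(v)\bigr)
\]
has a solution with $\|v\|_1\lesssim\delta^{-3}\|f'-1\|_6\leq\delta$.
This equation gives $\|v\|_{k+1/2}\lesssim\|v\|_k+\delta^{-3}\|f'-1\|_{k+5}$ for $k\geq1$.
So $h=h_v$ is smooth, and its estimate follows by interpolation.

The equation for $v$ implies that $\Sch(h(\cdot+2\alpha))-\Sch(f\circ h)$ is constant.
Let $v_1$ and $v_2$ be the quotients of the second by the first derivative for these two maps.
They are small, have mean zero, and satisfy $v_1-v_2=\frac12\partial^{-1}((v_1+v_2)(v_1-v_2))$.
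Hence $v_1=v_2$, so that $f\circ h=h(\cdot+2\alpha)+\sigma$ with a constant $\sigma$.
If $\sigma\ne0$, then $h^{-1}\circ f\circ h-\id-2\alpha$ never vanishes, which contradicts the value of the rotation number.
Uniqueness holds because $\alpha/\pi$ is irrational.
\end{proof}

If $f$ is as in the lemma and $f^*$ is any circle map with rotation number $2\alpha^*$, then conjugating both maps by $h$ we obtain
\begin{equation}\label{compare}
\tfrac14\inf|f^*-f|\leq|\alpha^*-\alpha|\leq\sup|f^*-f|.
\end{equation}

The map $\varphi$ is not close enough to a rotation for Lemma \ref{lem:Herman}, so we make a preliminary conjugation.
For $V=0$ we have $\varphi=\id+2j+\ve^2\varphi_2+\ve^4\varphi_4+\ve^6\varphi_6+O(\ve^8)$,
where $\varphi_i$ is a $\pi$-periodic trigonometric polynomial of degree at most $i$.
By \eqref{tau2} and Lemma \ref{lem:twist}, the mean of $\varphi_2$ is $-2\ell$, where
\[
\ell=\frac12\int_0^j\Bigl(\lambda_2+\frac14\Theta^2\Bigr)\dd r>0.
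\]
By Lemma \ref{lem:zeros}, we can solve $h_i(\cdot+2j)-h_i=F$ whenever $F$ contains only the harmonics $2$, $4$, and $6$.
Doing so for $i=2,4,6$, we find $h^\ve=\id+\ve^2h_2+\ve^4h_4+\ve^6h_6$, with $h_i$ of degree at most $i$ and $h_i(0)=0$,
and a polynomial $L^\ve=j-\ell\ve^2+O(\ve^4)$, such that for every admissible pair
\begin{equation}\label{reduced}
f:=(h^\ve)^{-1}\circ\varphi\circ h^\ve=\id+2L^\ve+\tilde{f}, \qquad \|\tilde{f}\|_k\lesssim\delta^8(1+\Lambda_{k+\mu}).
\end{equation}
In particular, $L=L^\ve+O(\delta^8)$ is regular.
We mark by $*$ the objects belonging to a second admissible pair $(\ve^*,V^*)$ with the same $\delta$.
The mean value theorem gives
\begin{equation}\label{fLip}
\sup|\tilde{f}-\tilde{f}^*|\lesssim\delta^7|\ve-\ve^*|+\sup|V-V^*|.
\end{equation}

\begin{lemma}\label{lem:h}
Put $\Delta=|\ve-\ve^*|+\sup|V-V^*|$.
\begin{enumerate}
\item[{\rm (i)}]
If $L\in\sD$, there is an odd circle map $h$ with $\varphi\circ h=h(\cdot+2L)$, and $h-\id=O(\ve^2)$ is regular.
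Moreover, $|L-L^*|\lesssim\Delta$.
\item[{\rm (ii)}]
If $L,L^*\in\sD$, then $\|h-h^*\|_k\lesssim\delta^{-2}\Delta^{1/2}$ for $2k+\mu\leq k_1$.
\item[{\rm (iii)}]
If $\sup|V-V^*|\leq\delta^7|\ve-\ve^*|$, then $\delta|\ve-\ve^*|\lesssim|L-\alpha|+|L^*-\alpha|$ for every $\alpha\in\sD$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We compose $h^\ve$ with the conjugacy which Lemma \ref{lem:Herman} gives for $f$.
Since $c$ is even in $r$ and in $t$, we have $\Gamma_{-r}(-t)=-\Gamma_r(t)$ and hence $\varphi(-t)=-\varphi^{-1}(t)$.
So $-h(-\,\cdot)$ is also a conjugacy fixing $0$, and it equals $h$.
The last estimate follows from \eqref{compare} and \eqref{fLip}.

(ii) The odd function $v=h^{-1}\circ h^*-\id$ satisfies
\[
v(\cdot+2L^*)-v=h^{-1}\circ\varphi^*\circ h^*-h^{-1}\circ\varphi\circ h^*+2(L-L^*)=O(\Delta)
\]
uniformly.
Hence $\|v\|_{-2}\lesssim\delta^{-3}\Delta$, and we interpolate with $\|v\|_{2k+2}\lesssim1$.

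(iii) Choose a constant $\sigma$ such that $f+\sigma$ has rotation number $2\alpha$.
Lemma \ref{lem:Herman} applies to $f+\sigma$, so \eqref{compare} gives $|\sigma|\leq4|L-\alpha|$ and $\inf|f^*-f-\sigma|\leq4|L^*-\alpha|$.
By \eqref{reduced}, \eqref{fLip}, and $\ell>0$, we have $\delta|\ve-\ve^*|\lesssim\inf|f^*-f|$.
\end{proof}

Until the end of Section \ref{sect:lin2} we assume that $(\ve,V)$ is admissible and that $L\in\sD$.

\begin{lemma}\label{lem:coord}
There is a diffeomorphism $(r,t)\mapsto(\rho,T)$ of $\Sigma$ onto $[-L,L]\times\mathbb{T}$ with the following properties.
The functions $\rho-r$ and $T-t$ are regular, $O(\ve^2)$, and $\pi$-periodic in $t$.
The function $\rho$ is odd in $r$ and even in $t$, while $T$ is even in $r$ and odd in $t$.
On $r=j$ we have $\rho=L$ and $t=h(T)$.
Finally,
\begin{equation}\label{Pbox}
Pb=\frac{\varpi}{m}\bigl(\Box(mb)-(\Box m)b\bigr), \qquad \Box=\partial_T^2-\rho^{-1}\partial_\rho\rho\,\partial_\rho,
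\end{equation}
where $m,\varpi\in\sP$ are regular and equal to $1+O(\ve^2)$.
\end{lemma}

\begin{proof}
The function $\zeta(r,t)=h^{-1}(\Gamma_j(\Gamma_r^{-1}(t)))-L$ equals $t-r+O(\ve^2)$ and satisfies
\[
\dot\zeta+c\zeta_r=0, \qquad \zeta(\pm j,t)=h^{-1}(t)\mp L, \qquad \zeta(-r,-t)=-\zeta(r,t).
\]
We define $\rho$ and $T$ by $T\mp\rho=\zeta(\pm r,t)$.
All assertions before \eqref{Pbox} follow, and $\dot{T}=c\rho_r$, $\dot\rho=cT_r$.
With $\varpi=\dot{T}^2-\dot\rho^2$ we have $\dot{b}^2-c^2b_r^2=\varpi(b_T^2-b_\rho^2)$ and $\mathrm{d}\rho\,\mathrm{d}T=c^{-1}\varpi\,\mathrm{d}r\,\mathrm{d}t$.
Hence $Pb=\frac{\varpi}{rc}((rcb_T)_T-(rcb_\rho)_\rho)$, which is \eqref{Pbox} with $m=(rc/\rho)^{1/2}$.
\end{proof}

Lemma \ref{lem:calc} applies to the diffeomorphism $(r,t)\mapsto(j\rho/L,T)$ of $\Sigma$.
So regularity has the same meaning in both coordinate systems.

\section{The linearized system I}\label{sect:lin1}
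A variation $(\psi,\hat{p})$ of $U$ produces the variations $\bm{y}=-\int_s^S\psi\bm{n}\dd s$ of $\bm{x}$ and $\nu=s\hat{p}$ of $\tau$.
The equation $\partial_U\Phi[\psi,\hat{p}]=\bm{f}$ is equivalent to
\begin{equation}\label{LEq}
\ddot{\bm{y}}-(\tau\bm{y}'+\nu\bm{e})'=\bm{f}, \qquad \bm{e}\cdot\bm{y}'=0, \qquad \nu|_{s=0}=0, \qquad \bm{y}|_{s=S}=\bm{0}.
\end{equation}
We write $\bm{y}=a\bm{e}+b\bm{n}$, $\kappa=\theta'$, and $w=\dot\theta$.
Note that $\kappa$ and $w$ are $O(\ve)$.
The first two equations become $\mathcal{L}(a,b,\nu)=(\bm{f}\cdot\bm{n},\bm{f}\cdot\bm{e},0)$, where
\begin{equation}\label{defL}
\mathcal{L}(a,b,\nu)=
\begin{pmatrix}
 Pb-w^2b+2w\dot{a}+\dot{w}a-(\tau\kappa a)'-\kappa\nu \\
 \ddot{a}-w^2a-2w\dot{b}-\dot{w}b+\tau\kappa(b'+\kappa a)-\nu' \\
 a'-\kappa b
\end{pmatrix}.
\end{equation}
All solution operators in this section take their values in the space of $(a,b,\nu)\in\sP\times\sA\times\sP$ with $\nu|_{s=0}=0$.
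Subscripts $a$ and $b$ denote their components.
We first ignore the condition at $s=S$.

\begin{lemma}\label{lem:K}
There exist an integer $\mu_0$ and an operator $\mathcal{K}\in\Op(\mu_0)$ on $\sA\times\sP\times\sP$ with $\mathcal{L}\mathcal{K}=1$.
The restriction of $\mathcal{K}_b$ to data of the form $(0,f_2,f_3)$ belongs to $\ve\Op(\mu_0)$.
\end{lemma}

\begin{proof}
Taking $a=\int_0^sf_3\dd s$, $b=0$, and $\nu=\int_0^s(\ddot{a}-w^2a+\tau\kappa^2a-f_2)\dd s$, we solve the last two equations.
Every term of the resulting error in the first equation contains $\kappa$ or $w$.
So it suffices to treat data $(f_1,0,0)$, that is, $\bm{f}=f_1\bm{n}$.

We look for $\bm{y}=\int_0^s\psi\bm{n}\dd s$ with
\[
\psi=\psi_0:=-f_1/p, \qquad \nu=\nu'=0 \qquad\mbox{on}\quad s=0.
\]
Then the first equation in \eqref{LEq} holds on $s=0$, and it remains to solve its derivative in $s$:
\[
\begin{cases}
 \ddot\psi-w^2\psi-(\tau\psi)''+\kappa^2\tau\psi-2\kappa\nu'-\kappa'\nu=\bm{f}'\cdot\bm{n}, \\
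 -2w\dot\psi-\dot{w}\psi-\nu''+\kappa^2\nu+2\kappa(\tau\psi)'+\kappa'\tau\psi=\bm{f}'\cdot\bm{e}.
\end{cases}
\]
Here $(\tau\psi)'=\tau'\psi+\frac{r}{2}p\psi_r$ and $(\tau\psi)''=p(\psi_{rr}+\frac3r\psi_r)+2p_r\psi_r+\tau''\psi$.
For $v=(\psi,\dot\psi/c,\psi_r,\nu,\nu')$ we obtain the Cauchy problem
\begin{equation}\label{Fuchs}
v_r+\frac3r(0,0,v_3,0,0)=H:=A\dot{v}+Bv+F, \qquad v|_{r=0}=(\psi_0,\dot\psi_0/c,0,0,0).
\end{equation}
The matrix $B$ is regular, $F$ is $\bm{f}'$ multiplied by a regular matrix, and the only non-zero entries of $A$ are $A_{23}=A_{32}=1/c$.
The first two equations are $\partial_rv_1=v_3$ and $\partial_r(cv_2)=\dot{v}_3$, so the relation $cv_2=\dot{v}_1$ propagates from $r=0$.

For $0\leq r\leq j$ we replace $3/r$ by $3/(r+\eta)$ with $\eta>0$.
This gives a symmetric hyperbolic system on $\mathbb{T}$ with evolution variable $r$, in which the modified term is dissipative.
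The energy estimate and Moser's inequalities give
\begin{equation}\label{energy}
\sup_r\|v(r)\|_{H^k(\mathbb{T})}\lesssim\|f_1\|_{k+\mu}+\Lambda_{k+\mu}\|f_1\|_\mu
\end{equation}
uniformly in $\eta$.
Since $v_3=(r+\eta)^{-3}\int_0^r(\sigma+\eta)^3H_3(\sigma)\dd\sigma$, the derivative $v_r$ is also uniformly bounded.
Letting $\eta\to0$ we get a solution of \eqref{Fuchs}.
It is unique by the energy estimate, and therefore has the required symmetries in $t$.

We extend $v_3$ oddly and the other components evenly in $r$.
Then on all of $[-j,j]$ we have
\[
\partial_rv_i=H_i \quad (i\ne3), \qquad \partial_rv_3=H_3-3\int_0^1\sigma^3H_3(\sigma r)\dd\sigma.
\]
These identities exchange one derivative in $r$ for one in $t$.
By induction on the number of derivatives in $r$, the function $v$ is smooth on $\Sigma$,
and $\|v\|_k$ is bounded by the right-hand side of \eqref{energy} with a larger $\mu$.
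\end{proof}

Next we construct two families of homogeneous solutions.
For a function $F$ on $\Sigma$, we let $(\tr F)(T)$ be its value at $s=S$, $t=h(T)$.
We also put
\[
\cJ_0=J_0(LD), \qquad \cJ_1=\ii J_1(LD).
\]
These multipliers belong to $\Op(-\frac12)$.

\begin{lemma}\label{lem:W}
There exists $\mathcal{W}\in\Op(\mu)$, acting on functions $g\in\sA$ on $\mathbb{T}$, such that $\mathcal{L}\mathcal{W}=0$,
$\mathcal{W}-(0,J_0(\rho D),0)\in\ve\Op(\mu)$, and
\begin{align*}
\tr(m\mathcal{W}_b)&\in\cJ_0+(\beta_0\cJ_0+\beta_1\cJ_1)\partial^{-1}+\ve^2\Op(-\tfrac52), \\
\tr\mathcal{W}_a&\in(\alpha_0\cJ_0+\alpha_1\cJ_1)\partial^{-1}+\ve\Op(-\tfrac52).
\end{align*}
Here $D$ acts in $T$, and $\alpha_i=O(\ve)$ and $\beta_i=O(\ve^2)$ are regular.
The functions $\alpha_0,\beta_0$ are odd and $\alpha_1,\beta_1$ are even.
Under $T\mapsto T+\pi$, the $\alpha_i$ change sign and the $\beta_i$ are invariant.
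\end{lemma}

\begin{proof}
Put $X_i=J_0(\rho D)\partial^{-i}g$ and $Z_i=\ii\rho J_1(\rho D)\partial^{-i}g$.
As operators on $g$ these belong to $\Op(-i)$, and
\[
\partial_TX_i=X_{i-1}, \quad \partial_TZ_i=Z_{i-1}, \quad \rho\partial_\rho X_i=Z_{i-1}, \quad \partial_\rho Z_i=\rho X_{i-1}.
\]
Let $\sM_i$ be the space of formal sums $\sum_{k\geq i}(A_kX_k+B_kZ_k)$ whose coefficients are regular, even in $\rho$, and independent of $g$.
The operators $\partial_t$ and $\tau\partial_s$ are combinations of $\partial_T$ and $\rho\partial_\rho$ with such coefficients.
So they map $\sM_i$ into $\sM_{i-1}$.

We can also integrate in $s$.
Indeed, $\partial_s=\sigma_1\rho^{-1}\partial_\rho+\sigma_2\partial_T$ with $\sigma_1=2\rho\rho_r/r=2+O(\ve^2)$ and $\sigma_2=2T_r/r=O(\ve^2)$.
Therefore
\[
\partial_s(\rho^2AX_{i+1}+BZ_{i+1})\equiv(\sigma_2\rho^2A+\sigma_1B)X_i+(\sigma_1A+\sigma_2B)Z_i \pmod{\sM_{i+1}}.
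\]
Since $\sigma_1^2-\sigma_2^2\rho^2$ is close to $4$, the two coefficients on the right can be prescribed.
By induction we obtain a right inverse $\mathcal{I}:\sM_i\to\sM_{i+1}$ of $\partial_s$, all of whose terms vanish at $s=0$.

Given $b\in\sM_i$, we solve the last two equations of $\mathcal{L}(a,b,\nu)=0$ by
\[
a=\mathcal{I}(\kappa b)\in\sM_{i+1}, \qquad
\nu=\mathcal{I}\bigl(\ddot{a}-w^2a-2w\dot{b}-\dot{w}b+\tau\kappa(b'+\kappa a)\bigr)\in\sM_i.
\]
Their coefficients are $O(\ve)$.
By \eqref{Pbox} and \eqref{defL}, the first equation becomes $\Box v=\mathcal{V}v$ for $v=mb$,
where $\mathcal{V}$ maps each $\sM_i$ into itself and multiplies the size of the coefficients by $O(\ve^2)$.
Now $\Box X_i=0$ and $\Box Z_i=-2X_{i-1}$, so that
\[
\Box(AX_{i+1}+BZ_{i+1})\equiv2\bigl(A_T-(\rho B)_\rho\bigr)X_i+2\bigl(B_T-\rho^{-1}A_\rho\bigr)Z_i \pmod{\sM_{i+1}}.
\]
The right-hand side equals a prescribed $FX_i+GZ_i$ if $A$ and $\rho B$ are the even and odd parts in $\rho$ of the solution $C$ of
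\[
2(C_T-C_\rho)=F+\rho G, \qquad C|_{\rho=0}=0.
\]
By induction we obtain a formal solution $v\in X_0+\sM_1$, in which all coefficients after the first are $O(\ve^2)$.
Each step commutes with $t\mapsto-t$ and $t\mapsto t+\pi$.
Hence each term of $b$ belongs to $\sA$, and each term of $a$ and $\nu$ to $\sP$.

Let $Y$ be the triple $(a,b,\nu)$ truncated after the index $N$.
Then $\mathcal{L}Y$ is a finite sum of terms of index at least $N-2$.
Its first component is $O(\ve^2)$ and the others are $O(\ve)$.
We put $\mathcal{W}g=Y-\mathcal{K}\mathcal{L}Y$ with $N=\mu_0+6$.
By Lemma \ref{lem:K}, the traces of the $a$- and $b$-components of the correction belong to $\ve\Op(-\frac52)$ and $\ve^2\Op(-\frac52)$, respectively.
It remains to note that $\tr X_i=\cJ_0\partial^{-i}g$ and $\tr Z_i=L\cJ_1\partial^{-i}g$.
\end{proof}

\begin{lemma}\label{lem:T}
There exists $\mathcal{T}\in\Op(\mu)$, acting on functions $g(t)\in\sP$ on $\mathbb{T}$, such that $\mathcal{L}\mathcal{T}=0$ and
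\[
\mathcal{T}_a|_{s=S}\in1+\ve\Op(-1), \qquad \mathcal{T}_b|_{s=S}\in\beta+\ve\Op(-1),
\]
where $\beta=O(\ve)$ is a regular function in $\sA$.
\end{lemma}

\begin{proof}
For $g$ with mean zero, we try
\[
Y=\sum_{i=0}^N\bigl(a_i\,\partial^{-i}g,\ b_i\,\partial^{-i}g,\ \nu_i\,\partial^{2-i}g\bigr).
\]
We collect the coefficients of $\partial^{2-i}g$ in the first two components of $\mathcal{L}Y$, and that of $\partial^{-i}g$ in the third.
This gives
\[
b_i-\kappa\nu_i=F_i, \qquad a_i-\nu_i'=G_i, \qquad a_i'=\kappa b_i,
\]
where $F_0=G_0=0$, and $F_i$ and $G_i$ are determined by the coefficients of lower index.
We impose $\nu_i|_{s=0}=0$, $a_0|_{s=S}=1$, and $a_i|_{s=S}=0$ for $i\geq1$.
Then $\nu_i$ solves $-\nu_i''+\kappa^2\nu_i=G_i'-\kappa F_i$ with $\nu_i|_{s=0}=0$ and with $\nu_i'|_{s=S}$ prescribed.
The homogeneous solution with Cauchy data $(0,1)$ at $s=0$ has derivative $1+O(\ve^2)$ at $s=S$.
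So this two-point problem has a unique solution, which is regular.
We have $(a_0,b_0,\nu_0)=(1,0,s)+O(\ve)$, and all other coefficients are $O(\ve)$.
Thus the map $g\mapsto\mathcal{L}Y$ belongs to $\ve\Op(1-N)$.
For constant $g$ we take $Y=(g,0,0)$, and the same conclusion holds.
Now put $\mathcal{T}g=Y-\mathcal{K}\mathcal{L}Y$ with $N=\mu_0+3$, and $\beta=b_0|_{s=S}$.
\end{proof}

By Lemma \ref{lem:calc}, $\mathcal{T}_a|_{s=S}$ has an inverse in $1+\ve\Op(-1)$.
We use it to impose $a|_{s=S}=0$, by putting
\[
\mathcal{W}^0=\mathcal{W}-\mathcal{T}(\mathcal{T}_a|_{s=S})^{-1}\mathcal{W}_a|_{s=S}, \qquad
\mathcal{K}^0=\mathcal{K}-\mathcal{T}(\mathcal{T}_a|_{s=S})^{-1}\mathcal{K}_a|_{s=S}.
\]
The three preceding lemmas give the following reduction.

\begin{proposition}\label{prop:red}
Let $f=(\bm{f}\cdot\bm{n},\bm{f}\cdot\bm{e},0)$ and $\mathcal{B}=\tr(m\mathcal{W}^0_b)$.
Then $\mathcal{K}^0f+\mathcal{W}^0g$ solves \eqref{LEq} if $\mathcal{B}g=-\tr(m\mathcal{K}^0_bf)$.
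We have $\mathcal{W}^0-(0,J_0(\rho D),0)\in\ve\Op(\mu)$ and
\begin{equation}\label{Bexp}
\mathcal{B}\in\cJ_0+(q_0\cJ_0+q_1\cJ_1)\partial^{-1}+\ve^2\Op(-\tfrac52),
\end{equation}
where $q_i=\beta_i-\alpha_i\tr(m\beta)=O(\ve^2)$ are regular and $\pi$-periodic, $q_0$ is odd, and $q_1$ is even.
\end{proposition}

Let $q$ be the mean of $q_1$.
It is obtained from $U$, $h$, and $L$ by finitely many of the operations in Lemma \ref{lem:calc} (i).
So it is a Lipschitz function of them in a Sobolev norm of fixed order.
By Lemma \ref{lem:h} and interpolation, two admissible pairs with $L,L^*\in\sD$ satisfy
\begin{equation}\label{qHolder}
|q|\lesssim\delta^2, \qquad |q-q^*|\lesssim\delta^{-2}\Delta^{1/2}.
\end{equation}

\section{The linearized system II}\label{sect:lin2}
The small divisors of the problem are
\[
d_l=J_0(lL)+\frac{q}{l}J_1(lL), \qquad l=1,3,5,\ldots.
\]
They are the eigenvalues of $\cD=\cJ_0+q\cJ_1\partial^{-1}$ on the functions $\cos lT$.

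\begin{lemma}\label{lem:NF}
There exist invertible operators $P_1,P_2\in1+\ve^2\Op(-1)$ on $\sA$ and $\cR\in\ve^2\Op(-\frac52)$ such that $\mathcal{B}P_1=P_2(\cD+\cR)$.
\end{lemma}

\begin{proof}
Write $\chi_\pm=\frac12(\chi(\cdot+L)\pm\chi(\cdot-L))$, and let $\chi$ be the odd $\pi$-periodic solution of $\chi_-=q-q_1$.
The divisors in this equation are $\sin lL$ with even $l$.
For $l=2,4$ they are bounded away from zero by Lemma \ref{lem:zeros}.
The higher harmonics of $q_1$ are of size $\ve^5$, because $q_1$ is regular.
Since $L\in\sD$, we get $\|\chi\|_k\lesssim\ve^2(1+\Lambda_{k+\mu})$.

By the asymptotic formulas for $J_0$ and $J_1$, the symbol of $\cJ_0\pm\cJ_1$ is
\[
\mathrm{e}^{\pm\ii lL}\sigma_\pm(l)+O(|l|^{-3/2}), \qquad \sigma_\pm(l)=\Bigl(\frac{2}{\pi L|l|}\Bigr)^{1/2}\mathrm{e}^{\mp\ii\frac\pi4\operatorname{sgn}l}.
\]
For odd $l$ and $l'$ we have $|\sigma_\pm(l)-\sigma_\pm(l')|\lesssim|l-l'|^{3/2}|l'|^{-3/2}$.
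So the commutator of $\sigma_\pm(D)$ with $\chi$ belongs to $\ve^2\Op(-\frac32)$, and
\[
\cJ_0\chi\in\chi_+\cJ_0+\chi_-\cJ_1+\ve^2\Op(-\tfrac32).
\]
Together with \eqref{Bexp}, this gives
\[
\mathcal{B}(1+\chi\partial^{-1})\in\cJ_0+(q_0+\chi_+)\partial^{-1}\cJ_0+q\cJ_1\partial^{-1}+\ve^2\Op(-\tfrac52).
\]
We take $P_1=1+\chi\partial^{-1}$ and $P_2=1+(q_0+\chi_+)\partial^{-1}$, and use Lemma \ref{lem:calc} (iii).
\end{proof}

\begin{proposition}\label{prop:inv}
There exists a constant $K\geq1$ such that for every finite set $\sR_0\subset\sR$ the following holds for sufficiently small $\delta$.
Suppose that $(\ve,V)$ is admissible, that $L\in\sD$, and that
\begin{equation}\label{Mel}
|d_l|\geq K\delta^2l^{-2} \quad\mbox{for all odd}\quad l\notin\sR_0.
\end{equation}
Then $\partial_U\Phi$ is bijective on $\sA\times\sP$, and its inverse belongs to $\delta^{-2}\Op(\mu)$.
\end{proposition}

\begin{proof}
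We divide the proof into three steps.

\medskip
\noindent
\textbf{Step 1.}
We reduce the inversion of $\cD+\cR$ to a finite-dimensional problem.
Let $\Pi$ be the projection onto the span of $\cos lT$ with $l\in\sR_0$, and put $\cD^\sharp=\cD^{-1}(1-\Pi)$.
By \eqref{Mel} we have $\cR\cD^\sharp\in K^{-1}\Op(-\frac12)$, with constants independent of $K$ and $\sR_0$.
We fix $K$ so large that $\mathcal{G}=(1+\cR\cD^\sharp)^{-1}\in\Op(0)$ exists.
Then
\[
(\cD+\cR)\cD^\sharp\mathcal{G}=1-\Pi\mathcal{G}.
\]
For $\zeta$ in the range of $\Pi$, the function $g^\zeta=\zeta-\cD^\sharp\mathcal{G}\cR\zeta$ satisfies
\[
(\cD+\cR)g^\zeta=M\zeta, \qquad M=\Pi(\cD+\mathcal{G}\cR)\Pi.
\]
The matrix $M$ is $O(\delta^2)$.
In Step 2 we show that $M^{-1}=O(\delta^{-2})$.
Given $F\in\sA$, the function $g=\cD^\sharp\mathcal{G}F+g^\zeta$ with $\zeta=M^{-1}\Pi\mathcal{G}F$ then solves $(\cD+\cR)g=F$.
So $\mathcal{B}$ has a right inverse in $\delta^{-2}\Op(2)$.
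By Proposition \ref{prop:red} and $(\psi,\hat{p})=(\bm{n}\cdot\bm{y}',\nu/s)$, the operator $\partial_U\Phi$ has a right inverse in $\delta^{-2}\Op(\mu)$.

\medskip
\noindent
\textbf{Step 2.}
Let $|\zeta|=1$ and write $g^\zeta=\sum_lg_l\cos lT$.
This function is bounded in $H^k$ for $k+\mu\leq k_1$, and $g_l=\zeta_l$ for $l\in\sR_0$.
If $l\in\sR_0$ and $l'=l\pm2>0$, then $d_{l'}$ is bounded away from zero by Lemma \ref{lem:zeros}.
Hence
\begin{equation}\label{neighbor}
g_{l'}=O(\ve^2).
\end{equation}
Let $(\bm{y},\nu)$ be the homogeneous solution $\mathcal{W}^0P_1g^\zeta$.
The following error terms are measured in $C^k$ for a fixed large $k$.
By Proposition \ref{prop:red} and Lemma \ref{lem:NF},
\[
y_1=b^0+O(\ve), \qquad b^0=\sum_lg_lu_l\cos lt, \qquad \bm{y}|_{s=S}=O(|M\zeta|)=O(\ve^2).
\]
In Cartesian components the equations are
\[
\ddot{y}_1=(\tau y_1'+\nu\sin\theta)', \qquad \ddot{y}_2=(\tau y_2'+\nu\cos\theta)', \qquad y_2'=-y_1'\tan\theta.
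\]
Put $\xi[b]=\cos t\int_s^S\Theta b'\dd s$.
The last two equations and $\nu|_{s=0}=0$ give
\[
y_2=\ve\xi[b^0]+O(\ve^2), \qquad \nu=\ve\Bigl(s\Theta(b^0)'\cos t+\int_0^s\ddot\xi[b^0]\dd s\Bigr)+O(\ve^2).
\]
We write the first equation as $\ddot{y}_1-(sy_1')'=((\tau-s)y_1'+\nu\sin\theta)'$.
We multiply it by $z_l=u_l\cos lt$ with $l\in\sR_0$ and integrate by parts.
Since $z_l$ vanishes at $s=S$, we obtain
\begin{equation}\label{Green}
S\int_{\mathbb{T}}(z_l'y_1)|_{s=S}\dd t=-\ve^2\mathfrak{h}(z_l,b^0)+O(\ve^3),
\end{equation}
where
\[
\mathfrak{h}(z,b)=\iint\bigl((\tau_2+s\Theta^2\cos^2t)z'b'-\dot\xi[z]\dot\xi[b]\bigr)\dd s\dd t.
\]
Only the harmonics $l$ and $l\pm2$ of $b^0$ contribute to $\mathfrak{h}(z_l,b^0)$.
So \eqref{neighbor} gives $\mathfrak{h}(z_l,b^0)=\zeta_l\mathfrak{h}(z_l,z_l)+O(\ve^2)$.
Using $\xi[z_l]=Q_l\cos t\cos lt$, \eqref{tau2}, and \eqref{solv}, we compute
\begin{align*}
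\mathfrak{h}(z_1,z_1)&=2\pi\Bigl(\frac38\int_0^Ss\Theta^4\dd s-\frac12\|Q_1\|^2\Bigr)=-2\pi\lambda_2\|u_1\|^2, \\
\mathfrak{h}(z_l,z_l)&=\pi\Bigl(\lambda_2l^2\|u_l\|^2+\frac34\int_0^Ss\Theta^2u_l'^2\dd s-\frac{l^2+1}{2}\|Q_l\|^2\Bigr) \qquad (l>1).
\end{align*}
By Lemmas \ref{lem:twist} and \ref{lem:nondeg}, none of these numbers is zero.
Thus \eqref{Green} gives $\ve^2|\zeta_l|\lesssim|M\zeta|+\ve^3$ for all $l\in\sR_0$.
It follows that $\ve^2\lesssim|M\zeta|$.

\medskip
\noindent
\textbf{Step 3.}
We prove injectivity.
Let $(\bm{y},\nu)$ solve \eqref{LEq} with $\bm{f}=\bm{0}$.
By Step 1, there is a solution $(\tilde{\bm{y}},\tilde\nu)$ with $\bm{f}=\bm{y}$.
The constraints and the boundary conditions give
\[
\iint|\bm{y}|^2\dd s\dd t=\iint(\tau\bm{y}'\cdot\tilde{\bm{y}}'-\dot{\bm{y}}\cdot\dot{\tilde{\bm{y}}})\dd s\dd t
=\iint\tilde{\bm{y}}\cdot\bigl(\ddot{\bm{y}}-(\tau\bm{y}'+\nu\bm{e})'\bigr)\dd s\dd t=0.
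\]
Hence $\bm{y}=\bm{0}$.
Then $(\nu\bm{e})'=\bm{0}$, so that $\nu=0$.
\end{proof}

We now fix $k_1$ so large that all the preceding estimates hold.

\section{Existence of solutions}\label{sect:exist}
This section is devoted to the proof of Theorem \ref{Th}.
The iteration is that of Moser \cite{Moser}, carried out in Lipschitz norms with respect to $\ve$ as in Baldi, Berti, and Montalto \cite{BBM}.

\medskip
\noindent
\textbf{Step 1.}
We choose the set $\sR_0$.
For a fixed $l\in\sR$, the expansion $L=j-\ell\ve^2+O(\ve^4)$ gives
\[
d_l=J_1(lj)\bigl(\ell l\ve^2+q/l\bigr)+O(\delta^4) \quad\mbox{as}\quad \delta\to0.
\]
Here $l^{-1/2}\lesssim|J_1(lj)|$ and $|q|\lesssim\delta^2$, uniformly in $l$.
For a fixed odd $l\notin\sR$, we have $d_l\to J_0(lj)\ne0$.
So there is a finite set $\sR_0\subset\sR$, independent of $\delta$, such that each odd $l\notin\sR_0$ satisfies
\begin{equation}\label{fixedl}
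|d_l|\geq2K\delta^2l^{-2} \quad\mbox{whenever $L\in\sD$ and $\delta$ is small in terms of $l$.}
\end{equation}
We fix this $\sR_0$.

\medskip
\noindent
\textbf{Step 2.}
We carry out the iteration.
Put $F(V)=\Phi(U^\ve+V,\lambda^\ve)$.
For a function $V$ of $\ve\in G\subset I$, let
\[
|V|_k=\sup_\ve\|V(\ve)\|_k+\delta^2\sup_{\ve\ne\ve^*}\frac{\|V(\ve)-V(\ve^*)\|_k}{|\ve-\ve^*|}.
\]
There is an integer $\mu\geq\max\{k_1,6\}$, fixed from now on, such that for $|V|_{3\mu}\leq\delta^{10}$ and $k\geq0$ we have
\begin{equation}\label{tameF}
\begin{cases}
 |F(V)|_k\lesssim\delta^{31}+|V|_{k+\mu}, \qquad |F'(V)H|_{2\mu}\lesssim|H|_{3\mu}, \\
 |F(V+H)-F(V)-F'(V)H|_{2\mu}\lesssim|H|_{3\mu}^2 \quad\mbox{if}\quad |H|_{3\mu}\leq1,
\end{cases}
\end{equation}
and, if the hypotheses of Proposition \ref{prop:inv} hold on $G$,
\begin{equation}\label{tameI}
|F'(V)^{-1}f|_k\lesssim\delta^{-2}\bigl(|f|_{k+\mu}+\delta^{-8}|V|_{k+\mu}|f|_\mu\bigr).
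\end{equation}
Indeed, \eqref{tameF} follows from Lemma \ref{lem:app} and Moser's inequalities.
For the Lipschitz part of \eqref{tameI}, let $A$ and $A^*$ be the values of $F'(V)$ at $\ve$ and $\ve^*$.
We apply Proposition \ref{prop:inv} twice to
\[
A^{-1}f-(A^*)^{-1}f^*=A^{-1}\bigl(f-f^*-(A-A^*)(A^*)^{-1}f^*\bigr).
\]
The weight $\delta^2$ in the norm absorbs the second factor $\delta^{-2}$.

Let $\Pi_N$ be smoothing operators on $\Sigma$ with $\|\Pi_Nf\|_{k+k'}\lesssim N^{k'}\|f\|_k$ and $\|(1-\Pi_N)f\|_k\lesssim N^{-k'}\|f\|_{k+k'}$ for $k,k'\geq0$.
They are obtained by extension in $r$ and mollification.
After averaging over the symmetries, they preserve $\sA$ and $\sP$.
We put
\[
\delta_i=\delta^{(3/2)^i}, \qquad N_i=\delta_i^{-1/(40\mu)}, \qquad G_0=I, \qquad V_0=0.
\]
Given $V_i$ on $G_i$, let $L_i$, $q^{(i)}$, and $d_l^{(i)}$ be the quantities associated with $(\ve,V_i(\ve))$.
We define
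\[
G_{i+1}=\bigl\{\ve\in G_i \,;\, L_i\in\sD,\ |d_l^{(i)}|\geq(1+2^{-i})K\delta^2l^{-2}\mbox{ for all odd }l\notin\sR_0\bigr\},
\]
and on $G_{i+1}$
\[
H_i=-F'(V_i)^{-1}F(V_i), \qquad V_{i+1}=V_i+\Pi_{N_{i+1}}H_i.
\]
The sets $G_i$ are closed, by \eqref{qHolder} and the continuity of the rotation number.

We claim that $\mathcal{E}_i=|F(V_i)|_{2\mu}$ satisfies $\mathcal{E}_i\leq\delta^{29}\delta_i$.
For $i=0$ this follows from \eqref{tameF}.
As long as the claim holds, \eqref{tameI} gives $|H_i|_\mu\lesssim\delta^{-2}\mathcal{E}_i$.
Since $N_{i+1}^{3\mu}\leq\delta_i^{-1/8}$, we get
\begin{equation}\label{incr}
|V_{i+1}-V_i|_k\lesssim\delta^{-2}N_{i+1}^k\mathcal{E}_i, \qquad |V_{i+1}-V_i|_{3\mu}\lesssim\delta^{27}\delta_i^{7/8}.
\end{equation}
By summation, $|V_i|_{3\mu}\leq\delta^{26}$ and $|V_i|_k\lesssim\delta^{26}N_i^k$.
Hence \eqref{tameF} and \eqref{tameI} remain applicable, and they give $|H_i|_k\lesssim N_i^{k+2\mu}$.
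Up to the quadratic remainder, $F(V_{i+1})$ equals $-F'(V_i)(1-\Pi_{N_{i+1}})H_i$.
The norm $|\cdot|_{2\mu}$ of this term is $O(N_{i+1}^{-k}N_i^{k+5\mu})$ for every $k$.
Therefore, for every $\sigma>0$,
\begin{equation}\label{rec}
\mathcal{E}_{i+1}\leq C_\sigma\delta_i^\sigma+C\delta^{-4}\delta_i^{-1/4}\mathcal{E}_i^2.
\end{equation}
Taking $\sigma=32$, we obtain the claim for $i+1$.

Now fix $\delta$.
If $\mathcal{E}_i=O(\delta_i^\sigma)$ as $i\to\infty$ for some $\sigma\geq1$, then \eqref{rec} improves the exponent to $(8\sigma-1)/6\geq\sigma+\frac16$.
So $\mathcal{E}_i$ decays faster than every power of $\delta_i$.
By \eqref{incr}, for $\ve\in G_\infty=\bigcap_iG_i$ the sequence $V_i$ converges in every $H^k$.
Its limit $V\in\sA\times\sP$ satisfies
\begin{equation}\label{limit}
F(V)=0, \qquad \|V\|_{3\mu}\leq\delta^{26}.
\end{equation}

\medskip
\noindent
\textbf{Step 3.}
We estimate the measure removed by the conditions $L_i\in\sD$.
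The bound $|V_i|_{3\mu}\leq\delta^{26}$ allows us to apply Lemma \ref{lem:h} (iii) to any two points of $G_i$.
All values of $L_i$ lie in $[j-2\ell\delta^2,j-\frac18\ell\delta^2]$.
The complement of $\sD$ is a union of open intervals of length $O(\delta^3l^{-5/2})$ centered at the multiples of $\pi/l$.
Those which meet $[j-3\ell\delta^2,j]$ have total length
\[
\lesssim\sum_l(1+\delta^2l)\delta^3l^{-5/2}\lesssim\delta^3.
\]
So every component $J$ of $\mathbb{R}\setminus\sD$ which contains a value of $L_i$ lies in $[j-3\ell\delta^2,j]$, and its endpoints belong to $\sD$.
We apply Lemma \ref{lem:h} (iii) with an endpoint of $J$ as $\alpha$.
It shows that $\{\ve\in G_i\,;\,L_i\in J\}$ has diameter $O(|J|/\delta)$.
Hence the measure removed for $i=0$ is $O(\delta^2)$.

For $i\geq1$ put $\eta_i=\delta^{26}\delta_{i-1}^{1/2}$.
On $G_i$ we have $L_{i-1}\in\sD$, and $|L_i-L_{i-1}|\leq\eta_i$ by \eqref{incr} and Lemma \ref{lem:h} (i).
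So if $L_i\in J$, then $L_i$ is within $\eta_i$ of an endpoint of $J$.
Since $\min\{\cdot,\eta_i\}$ is subadditive, the measure removed is
\[
\lesssim\delta^{-1}\sum_J\min\{|J|,\eta_i\}\lesssim\delta^{-1}\sum_ll\min\{l^{-5/2},\eta_i\}\lesssim\delta^{-1}\eta_i^{1/5}.
\]
The sum over all $i\geq0$ is $O(\delta^2)$.

\medskip
\noindent
\textbf{Step 4.}
We estimate the measure removed by the conditions on $d_l^{(i)}$.
Let $B_{i,l}$ be the set of $\ve\in G_i$ with $L_i\in\sD$ and $|d_l^{(i)}|<2K\delta^2l^{-2}$.
We first show that
\begin{equation}\label{Bil}
|B_{i,l}|\lesssim\delta l^{-5/4}.
\end{equation}
On $B_{i,l}$ we have $|J_0(lL_i)|\lesssim\delta^2l^{-3/2}$.
Since $xE(x)$ is bounded below for $x\geq1$, it follows that $l^{-1/2}\lesssim|J_1(lL_i)|$.
So the quotient $\Psi=J_0/J_1$ satisfies $|\Psi(lL_i)+q^{(i)}/l|\lesssim\delta^2l^{-3/2}$.
We divide $B_{i,l}$ into $O(1+\delta^2l)$ classes, according to the interval between consecutive zeros of $J_1$ which contains $lL_i$.
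On each such interval, $\Psi'=-1-\Psi^2+\Psi/x\leq-\frac34$ for $x\geq1$.
By Lemma \ref{lem:h} (iii), two points $\ve$ and $\ve^*$ of the same class therefore satisfy
\[
\delta|\ve-\ve^*|\lesssim|L_i-L_i^*|\lesssim\delta^2l^{-5/2}+l^{-2}|q^{(i)}-q^{(i)*}|.
\]
The first bound in \eqref{qHolder} gives $|\ve-\ve^*|\lesssim\delta l^{-2}$.
Using both bounds, we then get
\[
|q^{(i)}-q^{(i)*}|\lesssim\min\{\delta^2,\delta^{-2}l^{-1}\}\leq\delta l^{-1/4}.
\]
So each class has diameter $O(\min\{\delta l^{-2},l^{-9/4}\})$, which proves \eqref{Bil}.

By \eqref{fixedl}, each $B_{0,l}$ with $l\notin\sR_0$ is empty for small $\delta$.
By \eqref{Bil} and dominated convergence, the measure removed for $i=0$ is $o(\delta)$.
For $i\geq1$ and $\ve\in G_i$ with $L_i\in\sD$, \eqref{qHolder} gives
\[
|d_l^{(i)}-d_l^{(i-1)}|\lesssim l\eta_i+\delta^{-2}\eta_i^{1/2}\lesssim l\delta^{11}\delta_{i-1}^{1/4}.
\]
For $l\leq\delta_{i-1}^{-1/20}$ this difference is at most $2^{-i}K\delta^2l^{-2}$, so the condition on $d_l^{(i)}$ follows from that on $d_l^{(i-1)}$.
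By \eqref{Bil}, the larger $l$ remove a set of measure $O(\delta\,\delta_{i-1}^{1/80})$.
Summing over $i$ and adding the result of Step 3, we obtain
\[
|I\setminus G_\infty|=o(\delta) \quad\mbox{as}\quad \delta\to0.
\]

\medskip
\noindent
\textbf{Step 5.}
Let $G$ be the union of the sets $G_\infty$ over $\delta=2^{-k}$ with large $k$.
It has density one at $\ve=0$.
Let $\Omega_n$ be its image under
\[
\ve\mapsto\omega=\sqrt{S/\lambda^\ve}=\omega_n-\gamma_n(\ve/S)^2+O(\ve^4),
\]
where we used Lemma \ref{lem:twist}.
The derivative of this map is comparable to $-\ve$.
So $\Omega_n$ has density one at $\omega_n$ from the left, and $A=\ve/S+O(\ve^3)$.

For $\ve\in G$, \eqref{limit} and \eqref{scale} give a smooth planar solution of \eqref{HS} which is even in $t$ and has period $2\pi/\omega$.
Before the rescaling, Lemma \ref{lem:app} and \eqref{limit} give
\[
\bm{x}=(\ve u_1\cos t,\,s-S)+O(\ve^2), \qquad p=1+O(\ve^2)
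\]
in $C^2$ with respect to $(s,t)$.
This proves (ii) and (iii).
The first harmonic of $x_1(0,\cdot)$ is not zero, so the period is the least one.
This proves Theorem \ref{Th}.
\hfill$\Box$

\end{document}
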